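\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}
\newtheorem{lemma}[theor]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\cov}{Cov}

\title{Density classification by the one-dimensional \\ majority-traffic automaton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The majority-traffic automaton is a two-state, nearest neighbor probabilistic cellular automaton on $\Z$. At each step, each site applies the majority rule with probability $\alpha$ and the traffic rule otherwise. Bu\v{s}i\'c, Fat\`es, Mairesse and Marcovici asked whether a one-dimensional automaton can decide if the density $p$ of an initial product measure is above or below one-half. They conjectured that this one does for all positive $\alpha$ below some $\alpha_c \leq 1/2$. We prove the conjecture with $\alpha_c = 1/2$. For all $0 < \alpha < 1/2$ and $p \neq 1/2$, every site fixates in the majority state, on a time scale polynomial in $|p - 1/2|^{-1}$, whereas the system fluctuates when $p = 1/2$. We also prove that large rings are correctly classified when the bias is only a small negative power of their size.
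\end{abstract}

\section{Introduction}

In the density classification problem, sites holding one bit each must all learn the initial majority, using the same local rule and no extra memory. On finite rings no cellular automaton does this without error \cite{LB}. Bu\v{s}i\'c, Fat\`es, Mairesse and Marcovici \cite{BFMM} posed the problem on infinite graphs: starting from the product measure with density $p$, the system should converge to all ones if $p > 1/2$ and to all zeros if $p < 1/2$. They found solutions on $\Z^d$ for $d \geq 2$ and on regular trees, and left the line open. For the line they named three candidates. Two are deterministic and have range three \cite{GKL,KL}. The third, introduced by Fat\`es \cite{F}, is random and only looks at the nearest neighbors. It is the subject of this paper.

\medskip
\noindent{\bf Model description} --
The state at time $t = 0, 1, 2, \ldots$ is a configuration $\eta_t : \Z \to \{0, 1\}$. At each step, independently of everything else, site $x$ takes with probability $\alpha$ the majority value among $\eta_t (x - 1), \eta_t (x), \eta_t (x + 1)$. With probability $1 - \alpha$ it follows the traffic rule
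$$ \eta_{t + 1} (x) = \eta_t (x - 1) \ \text{ if } \eta_t (x) = 0, \qquad \eta_{t + 1} (x) = \eta_t (x + 1) \ \text{ if } \eta_t (x) = 1. $$
The two rules differ only on the patterns 110 and 100. The initial states are independent and equal to one with probability $p$. Exchanging zeros with ones and left with right preserves the dynamics, so we state results for $p \geq 1/2$ only. We say that the system {\bf fixates} if each site changes state finitely often, and that it {\bf fluctuates} if each site changes state infinitely often.

\medskip
\noindent{\bf Main results} --
Conjecture 1 of \cite{BFMM} asserts, for this model, that the density is classified whenever $0 < \alpha < \alpha_c$, for some $0 < \alpha_c \leq 1/2$. Fat\`es \cite{F} proved that a given ring is classified with arbitrarily small error if $\alpha$ is small enough, depending on the size of the ring. Hellouin de Menibus and Sablik \cite{HS} studied the interfaces of the infinite system as coalescing particles, which does not tell which state wins. The best published result on the problem on $\Z$ that we know of is due to Taati \cite{T}. It concerns the two deterministic candidates, and requires $p$ to be within about $0.0017$ of zero or one. Our first theorem covers all densities, and the largest range of $\alpha$ allowed by the conjecture.

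\begin{theor} \label{th:line}
Let $0 < \alpha < 1/2$.
\begin{enumerate}
\item[a.] There are $a, c, \nu > 0$, depending only on $\alpha$, such that for all $p > 1/2$, $x \in \Z$ and $t \geq 0$,
$$ P (\eta_u (x) = 0 \text{ for some } u \geq t) \ \leq \ 2 \exp \big(- c \, [(p - 1/2)^{\nu} \, t]^a \big). $$
In particular, the system fixates almost surely to all ones.
\item[b.] When $p = 1/2$, the system fluctuates. More precisely, almost surely, every finite interval is filled with ones at infinitely many times and with zeros at infinitely many times.
\end{enumerate}
\end{theor}

The second theorem shows that a single value of $\alpha$ works for all large rings.

\begin{theor} \label{th:ring}
Let $0 < \alpha < 1/2$, and consider the process on $\Z / n \Z$. There are $b, C > 0$ such that the following hold with probability tending to one as $n \to \infty$.
\begin{enumerate}
\item[a.] For fixed $p > 1/2$, all sites are in state 1 by time $(\log n)^C$.
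\item[b.] For $p = p_n \geq 1/2 + n^{-b}$, all sites are in state 1 by time $n$.
\end{enumerate}
\end{theor}

We do not treat $\alpha \geq 1/2$ or the deterministic candidates, and the exponents are not optimized.

Our description of the process resembles that of Lanchier and Scarlatos \cite{LS} for the constrained voter model, whose terminology we borrow. One forgets the states of the sites and follows signed charges on the edges, which either move or are held in blockades. Here, zeros and ones behave like their two extremist opinions and the checkerboard like their centrist opinion. The checkerboard can be invaded by both, whereas zeros and ones that run into each other form a blockade, which lasts until one side is used up. For the traffic rule alone, the description by charges is classical \cite{KS}. Unlike in \cite{LS}, charge is created in our system, and we cannot conclude by counting it. What the charges provide is a monotonicity that the sites do not have.

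We then follow the scheme of planar percolation \cite{K}: crossing estimates, a sharp threshold, and a finite-size criterion. The criterion uses the sparse islands of G\'acs \cite{G}, as in \cite{T}. The threshold comes from the decision tree inequality of \cite{OSSS}, whose use for phase transitions is due to \cite{DRT}. The obstacle to this scheme is the randomness of the dynamics. Sharp threshold inequalities produce influential variables, but these could be the coin flips of the dynamics, on which $p$ has no effect. This is what happens in the voter model, which is monotone and symmetric but never amplifies a bias. We overcome this by proving that the two sides of a blockade are rarely used up at nearly the same time. It follows that late coin flips hardly matter, and that influence can be traced back, scale by scale, to the initial configuration.

\medskip
\noindent{\bf Structure of the paper} --
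Sections \ref{sec:coupling} and \ref{sec:rears} describe the charged particles. Section \ref{sec:condition} gives the finite-size criterion. Section \ref{sec:long} contains the crossing estimate and the proof of Theorem \ref{th:line}.b. The coin flips are dealt with in Sections \ref{sec:encounter} and \ref{sec:late}. Theorems \ref{th:line}.a and \ref{th:ring} are proved in Sections \ref{sec:threshold} and \ref{sec:ring}. Throughout, $v := 1 - 2 \alpha \in (0, 1)$ and $I (x, r) := [x - r, x + r]$. Constants may depend on $\alpha$ but never on $p$.

\section{Coupling with charged particles} \label{sec:coupling}

We call $\{x, x + 1\}$ edge $x$ and give it the charge
$$ \xi_t (x) \ := \ \eta_t (x) + \eta_t (x + 1) - 1 \ \in \ \{-1, 0, +1\}. $$
Thus a positive particle sits between two ones and a negative particle between two zeros. A {\bf run} is a maximal interval of edges with the same nonzero charge. The left end of a positive run is its {\bf front} and the right end is its {\bf rear}. For negative runs it is the other way around. Every statement about one sign has a mirror image for the other sign, which we use freely.

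If all sites follow the traffic rule, the new charge of edge $x$ is
$$ \eta_t (x + 1) \, \eta_t (x + 2) - (1 - \eta_t (x - 1))(1 - \eta_t (x)), $$
so positive particles step left, negative particles step right, and they cancel on meeting. The pattern 110 occurs at the rear $b$ of a positive run, and using the majority rule there adds one to the charges of edges $b$ and $b + 1$. The pattern 100 is the mirror image.

The process $\xi_t$ can therefore be constructed from independent {\bf coins} $\omega_t^{\pm} (y)$, equal to $+1$ with probability $\alpha$ and to $-1$ otherwise. At time $t$,
$$ \begin{array}{l}
\text{a positive run $[a, b]$ {\bf covers} } [a - 1, \, b + \omega_t^+ (b)], \\[2pt]
\text{a negative run $[a, b]$ {\bf covers} } [a - \omega_t^- (a), \, b + 1],
\end{array} $$
and we set
\begin{equation} \label{eq:rule}
\xi_{t + 1} (x) \ = \ \ind \{x \text{ is covered by a positive run}\} - \ind \{x \text{ is covered by a negative run}\}.
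\end{equation}
The {\bf data} at $y$ consist of $\eta_0 (y)$ and the coins at $y$. Rule \eqref{eq:rule} has range one, so $\xi_t (x)$ depends only on the data in $[x - t, x + t + 1]$. The rule makes sense for all configurations in $\{-1, 0, 1\}^{\Z}$, including those that do not come from any $\eta$. We order these configurations coordinatewise.

\begin{lemma} \label{lem:monotone}
Two copies of the chain \eqref{eq:rule} that start ordered can be coupled so as to stay ordered. Moreover, increasing local functions of $\xi_t$ are positively correlated, and their expectations are nondecreasing in $p$.
\end{lemma}

\begin{proof}
Let $\xi \leq \xi'$. Each positive run $[a, b]$ of $\xi$ lies in a positive run $[a', b']$ of $\xi'$. If $b \leq b' - 2$, the first cover is contained in the second whatever the coins. For each run of $\xi'$, at most one run of $\xi$ has $b \geq b' - 1$ and lies in it, and we let these two runs share their coin. Doing the same for negative runs, with $\xi$ and $\xi'$ exchanged, preserves the order. Since $\xi_0$ is increasing in $\eta_0$, monotonicity in $p$ follows.

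By Harris' inequality \cite{H}, $\xi_0$ has positive correlations. So does $\xi_{t + 1}$ given $\xi_t$, because it is increasing in the coins $\omega_t^+$ and decreasing in the coins $\omega_t^-$. For increasing $f$ and $g$ we thus get
$$ E [f (\xi_{t + 1}) \, g (\xi_{t + 1})] \ \geq \ E \big[ E (f (\xi_{t + 1}) \mid \xi_t) \, E (g (\xi_{t + 1}) \mid \xi_t) \big]. $$
Both conditional expectations are increasing in $\xi_t$, and we conclude by induction.
\end{proof}

\medskip
From now on, runs are only discussed for configurations that come from some $\eta$. In these, opposite runs are separated by at least one empty edge, and runs of the same sign by at least two. Hence the cover of a positive run $[a, b]$ can meet another cover in only two ways.
\begin{itemize}
\item Edge $a - 2$ is negative. The two covers cancel at $a - 1$ and neither front advances. We call this a {\bf blockade} and say that both runs are {\bf blocked}.
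\item Edge $b + 2$ is negative and both coins equal $+1$. The two covers cancel at $b + 1$. We say that both rears are {\bf pushed}.
\end{itemize}
Nothing remains of the cover exactly when the run is blocked, has one edge, and its coin is $-1$. The run is then {\bf exhausted}. Otherwise, what remains is an interval, which lies in a run at time $t + 1$ called the {\bf successor}. The right end of this interval is the new position of the rear, unless the next edge is also positive, in which case two runs merge and the rear is {\bf caught}. A rear is {\bf destroyed} when it is caught or its run is exhausted, and is {\bf alive} until then. The following facts are immediate.
\begin{itemize}
\item No rear is ever created, and runs keep their order.
\item A positive rear moves by the value of its coin, except that it stays put when pushed.
\item The successor of a positive run $[a, b]$ contains $[a, b - 1]$. Its front is at most $a$, and at most $a - 1$ if the run is not blocked.
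\item A blockade persists until one of its two runs is exhausted.
\end{itemize}

\section{Lifetime of the rears} \label{sec:rears}

Let $\delta := n^{2/3}$. Let $G (n)$ be the event that every rear starting in $[-n, n]$ satisfies the following, up to time $n$ and while it is alive. It is not pushed after time $\delta$, and it stays within distance $\delta$ of the line that issues from its starting point with velocity $-v$ (positive rears) or $+v$ (negative rears).

\begin{lemma} \label{lem:good}
For all large $n$, we have $P (G (n)) \geq 1 - \exp (- n^{1/4})$.
\end{lemma}

\begin{proof}
The successive coins used by a given rear are independent with mean $-v$. By Hoeffding's inequality, outside an event of probability $\exp (- n^{1/4})$, their partial sums up to time $n$ stay within $v \delta / 4$ of their means for all rears starting in $[-4n, 4n]$. Pushes only move positive rears to the left and negative rears to the right, relative to these sums. So a positive rear and a negative rear on its right are at distance at least $2 + 2vu - v \delta / 2$ at time $u$, and cannot push each other after time $\delta / 4$. The total deviation is then at most $v \delta / 4 + \delta / 4 + 1 \leq \delta$.
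\end{proof}

\medskip
Whenever we use $G (n)$, the integer $n$ is a constant multiple of the scale under consideration. It is taken so large that all times involved are less than $n$, and that rears starting outside $[-n, n]$ stay too far away to matter. Between any two times, a rear then deviates from uniform motion by at most $2 \delta$. We fix the constants
$$ \Gamma := \lceil 8 / (v (1 - v)) \rceil, \qquad \kappa := 1 / (2 \Gamma), \qquad \Lambda := 22 \Gamma + 1. $$

\begin{lemma} \label{lem:sweep}
Assume $G (n)$ and let $d \geq \delta$. Suppose that a positive run has its front at $x$ at time $t$, and that neither it nor its successors are exhausted before time $t + \Gamma d$. Then all rears located in $[x - d, x)$ at time $t$ are destroyed by time $t + \Gamma d$.
\end{lemma}

\begin{proof}
While alive, these rears stay to the left of the front, which never exceeds $x$. After $u$ steps a negative one is at least at $x - d + vu - 2 \delta$, so it is destroyed within $u_0 := \lceil 3d / v \rceil$ steps.

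Now consider a positive one. After $u_0$ steps, and as long as it is alive, no negative run lies between it and the front. So the front is not blocked, and is at most $x - (u - u_0)$ after $u$ steps. The rear is at least at $x - d - vu - 2 \delta$. It is therefore destroyed once $(1 - v) u \geq 3d + u_0$, which holds for $u = \Gamma d$.
\end{proof}

\begin{lemma} \label{lem:separation}
On $G (n)$, at any time $t \geq 4 \Gamma \delta$, two rears are at least $\kappa t$ apart, unless the left one is negative and the right one is positive. In particular, a given edge is a rear at time $t$ with probability at most $C / t$.
\end{lemma}

\begin{proof}
Take two positive rears alive at time $t$, initially at distance $d$. Applying Lemma \ref{lem:sweep} at time zero to the run of the right one gives $t < \Gamma \max (d, \delta)$. Hence $d > t / \Gamma$, and their distance at time $t$ is at least $t / \Gamma - 2 \delta \geq \kappa t$. Two negative rears are handled by symmetry. A positive rear and a negative rear on its right are at distance at least $2vt - 2 \delta \geq \kappa t$. The last claim follows by counting the rears in $[0, t)$ and using translation invariance and Lemma \ref{lem:good}.
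\end{proof}

\begin{lemma} \label{lem:island}
Assume $G (n)$ and let $d \geq \delta$. If $\xi_t \equiv +1$ on $[x - 2 \Gamma d, x]$ and on $[x + d, x + d + 2 \Gamma d]$, then $\xi_{t + \Gamma d} \equiv +1$ on $[x - \Gamma d, x + d + \Gamma d]$.
\end{lemma}

\begin{proof}
The run containing $x + d$ is too long to be exhausted in $\Gamma d$ steps. By Lemma \ref{lem:sweep}, all rears in $[x, x + d)$ are destroyed by time $t + \Gamma d$. Rears move by at most one per step, so there is then no rear in $[x - \Gamma d, x + d + \Gamma d)$. Since edge $x - \Gamma d$ is still positive, so is the whole interval.
\end{proof}

\section{A sufficient condition for fixation} \label{sec:condition}

Let $\theta_t (p) := P (\xi_t (0) = +1)$. We show that fixation follows if this probability is close to one at a single large time.

\begin{lemma} \label{lem:condition}
There are $\ep_0, a > 0$ and $t_*$ such that, if $\theta_t (p) \geq 1 - \ep_0$ for some $t \geq t_*$, then
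$$ P (\xi_u (0) \neq +1 \text{ for some } u \geq r) \ \leq \ 2 \exp (- (r / t)^a / 4) \quad \text{for all } r \geq 0. $$
\end{lemma}

\begin{proof}
Let $\ell_k := 2t \Lambda^k$, and let $q_k$ be the probability that some edge of $[0, \ell_k]$ is not positive at time $\ell_k$.

We first bound $q_0$. Let $\kappa' := \kappa / (3 \Gamma)$ and $d := \lfloor \kappa' t \rfloor + 1$. By Markov's inequality, with probability at least $1 - 11 \ep_0 / \kappa'$, fewer than $d$ edges of $I (0, 5t)$ are not positive at time $t$. Assume this and $G (10t)$. Each maximal interval of nonpositive edges that meets $I (0, 4t)$ is preceded by a positive rear, and positive rears are at least $\kappa t > (2 \Gamma + 1) d$ apart. So Lemma \ref{lem:island} applies to each of these intervals. Thus $I (0, 3t)$ is positive at time $t + \Gamma d \leq 2t$, and $[0, 2t]$ is positive at time $2t$. Taking $\ep_0$ small and $t_*$ large, we get $q_0 \leq e^{-1} / (50 \Lambda^2)$.

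Next, cut $[-2 \ell_{k + 1}, 3 \ell_{k + 1}]$ into $5 \Lambda$ intervals of length $\ell_k$. Call one bad if it is not entirely positive at time $\ell_k$. Intervals whose indices differ by at least four are bad independently. If no two such intervals are both bad, all the nonpositive edges fit in an interval of length $4 \ell_k$. On $G (10 \ell_{k + 1})$, Lemma \ref{lem:island} with $d = 5 \ell_k$ then shows that $[0, \ell_{k + 1}]$ is positive at time $\ell_{k + 1}$. Therefore
$$ q_{k + 1} \ \leq \ 25 \Lambda^2 q_k^2 + \exp (- \ell_{k + 1}^{1/4}). $$
Since $\Lambda^{1/4} > 2$, induction gives $q_k \leq \exp (- 2^k) / (50 \Lambda^2)$ for $t_*$ large.

Finally, edge 0 is positive throughout the time interval $[\ell_k, \ell_{k + 1}]$ if $I (0, \ell_{k + 1})$ is positive at time $\ell_k$. So it fails to be positive at some time after $\ell_k$ with probability at most $\sum_{j \geq k} 2 \Lambda q_j \leq \exp (- 2^k)$. The lemma follows with $a := \log 2 / \log \Lambda$.
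\end{proof}

\section{Long runs and proof of Theorem \ref{th:line}.b} \label{sec:long}

The next lemma plays the role of the crossing estimates of percolation. Unless the negative particles have taken over, long positive runs are not rare.

\begin{lemma} \label{lem:long}
For all $\ep > 0$ there are $M, t_1$ and $c > 0$ with the following property. If $t \geq t_1$ and $P (\xi_r (0) = -1) \leq 1 - \ep$ for all $r \in [t / M, t]$, then
$$ P (\xi_t \equiv +1 \text{ on } I (0, Lt)) \ \geq \ c^L \quad \text{for all integers } L \geq 1. $$
\end{lemma}

\begin{proof}
Write $t = r + u$ with $r := \lceil t / M \rceil$. Let $w := (1 - v) / 3$ and $W := [(v + w) u, (1 - w) u]$. On $G (10t)$, we claim that
\begin{equation} \label{eq:growth}
\begin{array}{c}
\text{if, at time $r$, $W$ contains a positive particle and $I (0, 3u)$ no negative one,} \\[2pt]
\text{then $\xi_t \equiv +1$ on $I (0, wu / 2)$.}
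\end{array}
\end{equation}
Indeed, no negative particle enters $I (0, 2u)$ by time $t$. Follow the run of the positive particle, located at $y \in W$. Its front is not blocked while in $I (0, u)$, so it ends up to the left of $- wu / 2$. Its rear stays to the right of $y - vu - 2 \delta \geq wu / 2$. This proves \eqref{eq:growth}.

Sites spaced $2r + 1$ apart have independent, identically distributed states at time $r$. Two of them differ with probability at most $1/2$, and consecutive ones must differ if no particle lies between them. So we can fix $M$ such that, for large $t$, the interval $-W$ contains no particle with probability at most $\ep / 4$.

Suppose that $I (0, 3u)$ contained a positive particle at time $r$ with probability less than $\ep / 4$. The mirror image of \eqref{eq:growth} would give $P (\xi_t (0) = -1) \geq 1 - \ep / 2 - o (1)$, contrary to the assumption. By a union bound, $W$ therefore contains a positive particle with probability bounded below.

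If $[0, \ell]$ contains a negative particle, then edge 0 is negative or $(0, \ell]$ contains a negative rear. By Lemma \ref{lem:separation}, $[0, \ell]$ contains no negative particle at time $r$ with probability at least $\ep - C \ell / r$. This is at least $\ep / 2$ when $\ell$ is a small multiple of $r$.

All these events are increasing. By Lemma \ref{lem:monotone}, the assumption in \eqref{eq:growth} holds with probability bounded below, and hence so does its conclusion. A last use of positive correlations extends the interval to $I (0, Lt)$.
\end{proof}

\medskip
By symmetry and monotonicity, $P (\xi_r (0) = -1) \leq 1/2$ when $p \geq 1/2$. So there is $c_0 > 0$ such that
\begin{equation} \label{eq:plus}
P (\xi_t \equiv +1 \text{ on } I (0, Lt)) \ \geq \ c_0^L \quad \text{for all $p \geq 1/2$, all $L \geq 1$ and all large $t$.}
\end{equation}

\noindent{\it Proof of Theorem \ref{th:line}.b.}
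For $\ell = \Lambda^k$, consider the event that all edges $x$ with $2 \ell \leq |x| \leq (2 + 8 \Gamma) \ell$ are positive at time $\ell$. These events depend on disjoint sets of data, so by \eqref{eq:plus} infinitely many of them occur. By Lemma \ref{lem:good}, $G (100 \Gamma \ell)$ fails for finitely many $k$ only. Lemma \ref{lem:island} then shows that $I (0, \ell)$ is filled with ones at time $(1 + 4 \Gamma) \ell$ for infinitely many $k$. The same holds for zeros by symmetry. \qed

\section{Close encounters} \label{sec:encounter}

Lemma \ref{lem:separation} allows a negative rear and a positive rear to come close. This happens when the two sides of a blockade are nearly used up at the same time. A few coins then decide which side survives, and the survivor may grow into a long run. We now prove that such encounters are unlikely.

The reason is that what happens to the left of a positive rear singles out only a bounded number of positions from which it could have an encounter. For a rear in one of these positions to be alive in time, it must also avoid being caught from the right at every intermediate scale.

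In this section $p \geq 1/2$, the integer $K$ is fixed, $s := Kt$ and $G := G (100 s)$. We fix a small $\beta > 0$, put
$$ \tau := \lceil \beta t \rceil \qquad \text{and} \qquad \gamma := v \kappa \beta / 40, $$
and let $t$ be large, so that $\delta$ is negligible compared with $\gamma t$.

For an edge $\rho \in I (0, 45 s)$, the {\bf truncated process} $(\xi_u^{\rho})_{u \geq \tau}$ starts from $\xi_{\tau}$ with all particles strictly to the right of $\rho$ removed, and uses the same coins as $\xi$. When $\rho$ is a positive rear of $\xi_{\tau}$, we also call this rear $\rho$, and we write $r_u$ for its position in the truncated process. We say that $\rho$ is {\bf on course} at time $u$ if it is alive in the truncated process and
$$ |r_{u'} - \rho + v (u' - \tau)| \leq 2 \delta \quad \text{for all } \tau \leq u' \leq u. $$

\begin{lemma} \label{lem:agree}
Assume $G$, and let $\rho$ be on course at time $u \leq 2s$. Then $\xi_u = \xi_u^{\rho}$ on $(- \infty, r_u]$, and either
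\begin{enumerate}
\item[(i)] $\rho$ is alive in $\xi$ and located at $r_u$, or
\item[(ii)] $\rho$ is destroyed in $\xi$, and $\xi_u \equiv +1$ on $[r_u, r_u + \kappa \tau / 2]$.
\end{enumerate}
Moreover, $\rho$ is on course as long as it is alive in $\xi$.
\end{lemma}

\begin{proof}
We use induction on $u$. In case (i), the runs up to $r_u$ have the same covers in both processes. A run further right could only affect an edge of $(- \infty, r_{u + 1}]$ by pushing $\rho$, which $G$ excludes. In case (ii), the last run of $\xi_u^{\rho}$ is replaced in $\xi_u$ by a longer one with the same front, whose cover includes $r_u + 1$ and meets no other cover near $r_u$. In both cases, if $\rho$ is on course at time $u + 1$, the two processes agree on $(- \infty, r_{u + 1}]$.

If $\rho$ is alive in $\xi$ at time $u + 1$, it has used the same coin in both processes and has not been pushed. So it is at $r_{u + 1}$, and it is on course by $G$. If it is on course but destroyed in $\xi$, the run of $\xi_{u + 1}$ containing $r_{u + 1}$ has another rear. By Lemma \ref{lem:separation}, that rear was at distance at least $\kappa \tau$ from $\rho$ at time $\tau$. So it is now at distance at least $\kappa \tau - 4 \delta$ from $r_{u + 1}$, which gives (ii).
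\end{proof}

\medskip
Let $H (\rho)$ be the event that $\rho$ is a positive rear of $\xi_{\tau}$ and that, at some time $u \in [t/2, 2s]$, it is on course and $\xi_u^{\rho}$ has a negative rear in $[r_u - \gamma t, r_u)$. While $\rho$ is on course, the truncated process uses no coin to the right of $\rho + 2 \delta$. Hence $H (\rho)$ depends only on the data in $(- \infty, \rho + 2 \tau]$.

\begin{lemma} \label{lem:count}
For large $t$, we have $\sum_{|\rho| \leq 45 s} P (H (\rho)) \leq C_K$, where $C_K$ does not depend on $\beta$.
\end{lemma}

\begin{proof}
Assume $G$. To each $\rho$ for which $H (\rho)$ occurs, at a time $u$, we assign a rear of $\xi$ that is alive at time $u$. In case (i) of Lemma \ref{lem:agree}, we take $\rho$ itself. In case (ii), we take the negative rear $y$ in the definition of $H (\rho)$, which is also a rear of $\xi_u$.

In case (ii), edge $r_u$ stays positive for $\kappa \tau / 2$ more steps, and $y$ cannot cross it. So $y$ is destroyed within $(\gamma t + 2 \delta) / v + 1 \leq \kappa \tau / 20$ steps. Suppose that the same $y$ is assigned to $\rho \neq \rho'$, at times $u$ and $u'$. Then $|u - u'| \leq \kappa \tau / 20$, so the corresponding positions satisfy $|r_u - r'_{u'}| \leq \kappa \tau / 20 + \gamma t$. But $|\rho - \rho'| \geq \kappa \tau$ and both are on course, so this distance is at least $\kappa \tau - \kappa \tau / 20 - 4 \delta$, a contradiction.

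The assignment is thus injective. The rears assigned are in $I (0, 50 s)$ at time $\lceil t/2 \rceil$, so by Lemma \ref{lem:separation} their number is bounded in terms of $K$ alone. The complement of $G$ contributes $o (1)$ to the expected number of $\rho$.
\end{proof}

\begin{lemma} \label{lem:encounter}
For all $K$ and $\ep > 0$ there is $\gamma > 0$ such that, for all large $t$ and all $p \geq 1/2$, the following holds with probability at least $1 - \ep$. At each time in $[t/2, 2s]$, any two rears in $I (0, 40 s)$ are more than $\gamma t$ apart.
\end{lemma}

\begin{proof}
Let $k$ be the number of scales $\ell = \Lambda^j \tau$, $j \geq 0$, with $\ell \leq t / (12 \Gamma)$. Let $Z (\rho)$ be the event that, for one of these scales,
$$ \xi_{\ell} \equiv +1 \quad \text{on} \quad [\rho + 4 \ell, \, \rho + (4 + 6 \Gamma) \ell]. $$
The events at different scales depend on disjoint sets of data, all in $[\rho + 3 \tau, \infty)$. So $Z (\rho)$ is independent of $H (\rho)$, and by \eqref{eq:plus} it fails with probability at most $(1 - c)^k$, for some $c > 0$ depending only on $\alpha$. On $G \cap Z (\rho)$, a rear located at $\rho$ at time $\tau$ is destroyed by time $(1 + 5 \Gamma) \ell < t / 2$. This is Lemma \ref{lem:sweep} applied at time $\ell$ with $d = 5 \ell$.

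Now assume $G$, and suppose that two rears violate the conclusion. By Lemma \ref{lem:separation}, the left one is negative and the right one is positive. Let $\rho$ be the position of the latter at time $\tau$. Then $H (\rho)$ occurs, by Lemma \ref{lem:agree}, and $Z (\rho)$ does not. By Lemma \ref{lem:count}, the probability of a violation is at most
$$ P (G^c) + \sum_{|\rho| \leq 45 s} P (H (\rho)) \, P (Z (\rho)^c) \ \leq \ o (1) + C_K (1 - c)^k. $$
We can make $k$ as large as we wish by taking $\beta$ small.
\end{proof}

\section{Resampling the late coins} \label{sec:late}

Let $\tilde \xi$ be a copy of the process that coincides with $\xi$ up to time $t$ and uses independent coins afterwards. As before, $s = Kt$.

\begin{lemma} \label{lem:late}
For fixed $K$ and for each sign $\sigma = \pm 1$, uniformly in $p \geq 1/2$,
$$ P \big( \xi_s \equiv \sigma \text{ on } I (0, 12 s) \ \text{ but } \ \tilde \xi_{2s} \not\equiv \sigma \text{ on } I (0, 8s) \big) \ \to \ 0 \quad \text{as } t \to \infty. $$
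\end{lemma}

\begin{proof}
Fix $\gamma > 0$. By Lemmas \ref{lem:good} and \ref{lem:encounter}, it suffices to prove that, for large $t$, the event cannot occur if both processes satisfy $G (100 s)$ and the conclusion of Lemma \ref{lem:encounter}. Assume on the contrary that there are such pairs of trajectories along a sequence $t \to \infty$. Steps 1--3 apply to either process, in $I (0, 30 s)$.

\medskip
\noindent{\it Step 1: runs of length $o (t)$ are blocked.}
Take a run that is not blocked at a time $u \in [t, 2s]$, and follow the run of its rear backward in time. While it is not blocked, its front advances at speed at least one and its rear at speed $v$, up to an error $2 \delta$. So if it was not blocked since time $t / 2$, its length is at least $(1 - v) t / 2 - o (t)$. Otherwise, consider the last time it was blocked. The opposite run was exhausted at that step, so the opposite rear was two edges away from the front. The length was then at least $\gamma t - 2$, and it is still at least $\gamma t - o (t)$ at time $u$.

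\medskip
\noindent{\it Step 2: limit profiles.}
The number of runs is bounded at all times in $[t, 2s]$, and only edges next to the end of a run can change in one step. So the profiles $z \mapsto \xi_{\lfloor rt \rfloor} (\lfloor zt \rfloor)$, for $1 \leq r \leq K$, have a bounded number of jumps and are uniformly Lipschitz in $r$ for the $L^1$ norm, up to $O (1/t)$. Along a subsequence they converge in $L^1$ to step functions $\phi_r$ that depend continuously on $r$. Define $\tilde \phi_r$ in the same way. We have $\phi_1 = \tilde \phi_1$.

\medskip
\noindent{\it Step 3: the motion of the jumps.}
We claim that, for a short time after any $r < K$, no new jump appears, and each jump of $\phi_r$ moves at a velocity given by the values on its two sides:
$$ \begin{array}{c|ccccc}
\text{(left, right)} & (+1, 0) & (0, -1) & (0, +1) & (-1, 0) & (-1, +1) \\ \hline
\text{velocity} & -v & +v & -1 & +1 & 0
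\end{array} $$
Pass to a further subsequence along which the ends of the runs at time $\lfloor rt \rfloor$, divided by $t$, converge. Ends with the same limit form a cluster, and a run is long if its two ends are not in the same cluster. Each cluster contains at most one rear.

Suppose that a cluster contains a rear, say positive, and also some other end. If that end is to the right of the rear, the next run to the right starts in the cluster with a front, so it is positive and long. If it is to the left, the run of the rear is not long. By Step 1 it is blocked by a negative run, which must be long. Either way, the rear is at distance $o (t)$ ahead of the front of a long run. By Lemma \ref{lem:sweep}, it is destroyed in $o (t)$ steps.

So after $o (t)$ steps, each cluster is either a single rear or contains no rear. A single rear gives the first two columns of the table. A cluster without rears is empty, or is a single front, or consists of two facing fronts, which form a blockade after $o (t)$ more steps. These cases give no jump, the next two columns, and the last column, respectively. The resulting ends keep the stated velocities until two clusters meet. This proves the claim.

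\medskip
\noindent{\it Step 4: conclusion.}
Consider the largest $r \leq K$ such that $\phi_r = \tilde \phi_r$ almost everywhere on $\{|z| < 20 K - r\}$. It exists by continuity. Since all velocities are at most one in absolute value, Step 3 shows that $r = K$. Hence $\tilde \phi_K = \sigma$ on $(-12 K, 12 K)$. By the description in Step 3, applied at $r = K$, all clusters of $\tilde \xi_s$ in this interval disappear in $o (t)$ steps. So $\tilde \xi \equiv \sigma$ on $I (0, 11 s)$ at a time $s + o (t)$, and therefore on $I (0, 8s)$ at time $2s$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{th:line}.a} \label{sec:threshold}

Fix $p_0 \in (1/2, 3/4]$ and, in the notation of Lemma \ref{lem:condition}, let
$$ T_0 \ := \ \inf \{t \geq t_* : \theta_t (p_0) \geq 1 - \ep_0\}. $$
Our goal is to bound $T_0$. Let $T < T_0$ and $p \in [1/2, p_0]$. Then $\theta_t (p) < 1 - \ep_0$ for $t_* \leq t \leq T$. By \eqref{eq:plus} and the mirror image of Lemma \ref{lem:long}, there are $c_1 > 0$ and $t_2$, depending only on $\alpha$, such that
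\begin{equation} \label{eq:both}
P (\xi_t \equiv \sigma \text{ on } I (0, Lt)) \ \geq \ c_1^L \quad \text{for } \sigma = \pm 1, \ L \geq 1, \ t_2 \leq t \leq T.
\end{equation}

For any configuration $\xi$, let $F_t (\xi)$ be the probability that the chain \eqref{eq:rule} started from $\xi$ has a positive particle at edge 0 after $T - t$ steps. This is a local increasing function, and $E F_t (\xi_t) = \theta_T (p)$. Write $\xi^{I \pm}$ for $\xi$ with all the edges of $I$ set to $\pm 1$. We measure the influence of an interval at time $t$, and the total influence at scale $t$, by
$$ O_t (I) := E \big[ F_t (\xi_t^{I +}) - F_t (\xi_t^{I -}) \big] \qquad \text{and} \qquad X_t := \frac{1}{t} \sum_{x \in \Z} O_t (I (x, 4t)). $$
The sum is finite, and clearly $X_T \geq 1$. We will show that $X_t$ grows geometrically as the scale decreases.

If a random variable $h$ depends only on the data in $I (x, r)$, then
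\begin{equation} \label{eq:local}
|\cov (F_t (\xi_t), h)| \ \leq \ E |h| \cdot O_t (I (x, r + t + 1)).
\end{equation}
To see this, resample these data to get $\xi'_t$. The covariance equals $E [h \, (F_t (\xi_t) - F_t (\xi'_t))]$. The two configurations agree outside $J := I (x, r + t + 1)$. So the difference is bounded in absolute value by $F_t (\xi_t^{J +}) - F_t (\xi_t^{J -})$, which is independent of $h$.

\begin{lemma} \label{lem:cover}
For each integer $L \geq 1$ there is $C_L$ such that $\sum_x O_t (I (x, Lt)) \leq C_L \, t X_t$ for $t_2 \leq t \leq T$.
\end{lemma}

\begin{proof}
Let $I := I (x, Lt)$ and $A := \{\xi_t \equiv +1 \text{ on } I\}$. On $A$ we have $\xi_t = \xi_t^{I +}$, so positive correlations give
$$ P (A) \, \big( E F_t (\xi_t^{I +}) - \theta_T (p) \big) \ \leq \ \cov (F_t (\xi_t), \ind_A). $$
Write $I$ as the union of $L$ intervals $I (x_j, t)$, and let $A_j$ be the corresponding events. The function $\sum_j \ind_{A_j} - \ind_A$ is increasing. By positive correlations and \eqref{eq:local},
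$$ \cov (F_t (\xi_t), \ind_A) \ \leq \ \sum_j \cov (F_t (\xi_t), \ind_{A_j}) \ \leq \ \sum_j O_t (I (x_j, 4t)). $$
The same argument bounds $\theta_T (p) - E F_t (\xi_t^{I -})$. We conclude by using \eqref{eq:both} and summing over $x$.
\end{proof}

\medskip
We now take $K := \Lambda^m$ and $s := Kt$, with $t \geq t_2$ and $2s \leq T$. Let
$$ A_x^{\sigma} := \{\xi_s \equiv \sigma \text{ on } I (x, 12 s)\} \qquad \text{and} \qquad S := \sum_{x \in \Z} \ \sum_{\sigma = \pm 1} \sigma \cov (F_t (\xi_t), \ind_{A_x^{\sigma}}). $$
The next two lemmas bound $S$ from below and from above. In both, how large $t$ must be depends only on $\alpha$ and $m$.

\begin{lemma} \label{lem:lower}
For large $t$, we have $S \geq c_1^{12} \, s X_{2s}$.
\end{lemma}

\begin{proof}
Let $\tilde \xi$ be as in Section \ref{sec:late}. Put $A := A_x^{+1}$, $I := I (x, 8s)$, $J := I (x, 17 s)$ and $B := \{\tilde \xi_{2s} \equiv +1 \text{ on } I\}$. Given $\xi_t$, the process $\tilde \xi$ is independent of $A$. Hence
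$$ \begin{array}{rcl}
E [F_t (\xi_t) \ind_A] & = & E [F_{2s} (\tilde \xi_{2s}) \ind_A] \\[4pt]
& \geq & E [F_{2s} (\tilde \xi_{2s}^{I +}) \ind_A] - E \big[ (F_{2s} (\tilde \xi_{2s}^{J +}) - F_{2s} (\tilde \xi_{2s}^{J -})) \, \ind_{A \setminus B} \big].
\end{array} $$
In the first term, the two factors are conditionally independent given $\xi_t$, and their conditional expectations are increasing. So this term is at least $P (A) \, E F_{2s} (\xi_{2s}^{I +})$. In the second term, the two factors depend on disjoint sets of data. Therefore
$$ \cov (F_t (\xi_t), \ind_A) \ \geq \ c_1^{12} \big( E F_{2s} (\xi_{2s}^{I +}) - \theta_T (p) \big) - P (A \setminus B) \, O_{2s} (J). $$
By Lemma \ref{lem:late}, $P (A \setminus B) = o (1)$. Adding the corresponding inequality for $\sigma = -1$, summing over $x$ and using Lemma \ref{lem:cover}, we obtain $S \geq (c_1^{12} - o (1)) \, 2s X_{2s}$.
\end{proof}

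\medskip
The upper bound uses the following inequality of O'Donnell, Saks, Schramm and Servedio \cite[Section 3.3]{OSSS}. On a finite product probability space, let $f$ take values in $[-1, 1]$ and be computed by a decision tree that reads coordinate $i$ with probability $\pi_i$. Then, for every real function $g$,
\begin{equation} \label{eq:osss}
|\cov (f, g)| \ \leq \ \sum_i \pi_i \, E |g - g^{(i)}|,
\end{equation}
where $g^{(i)}$ is the value of $g$ after coordinate $i$ is resampled. Our tree recursively skips the parts of the input that turn out not to matter, as in the evaluation of game trees \cite{Sn}.

\begin{lemma} \label{lem:upper}
There is $\lambda < 1$, not depending on $m$, such that $S \leq 62 \lambda^m s X_t$ for large $t$.
\end{lemma}

\begin{proof}
Fix $x$. Cell $i$ consists of the initial states, and of the coins used before time $t$, located in $x + [it, (i + 1) t)$. The cells determine $\xi_t$. The remaining coins are called late, and the tree knows them for free.

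The cells are the blocks of level 0. A block of level $k$ is made of $\Lambda$ consecutive blocks of level $k - 1$, and has length $\ell_k := \Lambda^k t$. We use the thirty blocks of level $m$ that tile $x + [-15 s, 15 s)$. Let $G$ be the event $G (100 s)$ translated to $x$. We define by induction how to {\bf treat} a block, using only data located in it, in such a way that the following holds.
\begin{quote}
If $[j, j')$ is a union of treated blocks of level $k$, then the cells that have been read and the late coins in $[j, j')$ provide a guess for $\xi_{\ell_k}$ on $[j + 2 \ell_k, j' - 2 \ell_k]$. This guess is correct on $G$.
\end{quote}
Treating a cell means reading it. To treat a block of level $k$, put $\ell := \ell_{k - 1}$ and first treat all its sub-blocks except the middle one, say $[z, z + \ell)$. This provides a guess for $\xi_{\ell}$ on the two intervals
$$ [z - (2 + 10 \Gamma) \ell, \, z - 2 \ell] \qquad \text{and} \qquad [z + 3 \ell, \, z + (3 + 10 \Gamma) \ell]. $$
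If this guess is $+1$ everywhere, we skip the middle sub-block. Otherwise we treat it too.

When it is skipped, we guess that all edges within $5 \Gamma \ell$ of $[z - 2 \ell, z + 3 \ell]$ are positive at time $(1 + 5 \Gamma) \ell$. This is correct on $G$, by Lemma \ref{lem:island} with $d = 5 \ell$. The other edges at that time are out of reach of the missing information, and are computed from the guess at time $\ell$ by rule \eqref{eq:rule}. Running the rule up to time $\ell_k$ completes the induction.

By \eqref{eq:plus} and Lemma \ref{lem:good}, the middle sub-block is skipped with probability at least $c_2 := c_0^{\Lambda} / 2$. This decision is independent of the data in that sub-block. So the expected number of cells read when treating a block of level $m$ is at most
$$ (\Lambda - c_2)^m \ = \ \lambda^m K \qquad \text{where} \quad \lambda := 1 - c_2 / \Lambda. $$

Treating the thirty blocks gives a guess $f \in \{0, 1\}$ for $\ind_{A_x^{\sigma}}$, correct on $G$. Let $\pi_i$ be the probability that cell $i$ is read. It does not depend on $x$, and $\sum_i \pi_i \leq 30 \lambda^m K$. Resampling cell $i$ only changes $\xi_t$ inside $I (x + it, 4t)$. We apply \eqref{eq:osss} with $g = F_t (\xi_t)$ for fixed late coins, and average over these coins, on which $g$ does not depend. We bound the error $\ind_{A_x^{\sigma}} - f$ using \eqref{eq:local}. This gives
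$$ |\cov (F_t (\xi_t), \ind_{A_x^{\sigma}})| \ \leq \ \sum_i \pi_i \, O_t (I (x + it, 4t)) + P (G^c) \, O_t (I (x, 17 s)). $$
Summing over $x$ and $\sigma$ and using Lemma \ref{lem:cover} yields $S \leq 2 \, (30 \lambda^m K + o (1)) \, t X_t$.
\end{proof}

\medskip
Fix $m$ such that $62 \lambda^m \leq c_1^{12} / 2$. By Lemmas \ref{lem:lower} and \ref{lem:upper}, there is $t_3$, depending only on $\alpha$, such that
\begin{equation} \label{eq:double}
X_t \ \geq \ 2 X_{2Kt} \quad \text{whenever } t \geq t_3 \text{ and } 2Kt \leq T.
\end{equation}
It remains to relate the smallest scale to the effect of $p$.

\begin{lemma} \label{lem:russo}
For $T \geq t_3$, we have $X_{t_3} \leq C \, \theta_T' (p)$, where $C$ depends only on $\alpha$.
\end{lemma}

\begin{proof}
View $F_0$ as an increasing function of $\eta_0$. Let $D_y$ be the expected increase in $F_0$ when $\eta_0 (y)$ is changed from 0 to 1. Russo's formula reads $\theta_T' (p) = \sum_y D_y$.

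Let $I := I (x, 4 t_3)$ and $J := I (x, 5 t_3 + 1)$. Consider the process obtained by setting $\eta_0$ to one on $J$. It can be coupled above $\xi$, and it is positive on $I$ at time $t_3$. So it dominates $\xi_{t_3}^{I +}$ at that time. The same argument applies with zeros. Hence $O_{t_3} (I)$ is at most the expected increase in $F_0$ when all of $J$ is changed from zeros to ones.

Change the sites of $J$ one at a time. Every pattern on $J$ has probability at least $4^{- |J|}$, so $O_{t_3} (I) \leq 4^{|J|} \sum_{y \in J} D_y$. Summing over $x$ completes the proof.
\end{proof}

\medskip
Suppose that $T := (2K)^j t_3 < T_0$. By \eqref{eq:double}, Lemma \ref{lem:russo} and $X_T \geq 1$, we have $\theta_T' (p) \geq 2^j / C$ for all $p \in [1/2, p_0]$. Integrating gives $2^j \leq C / (p_0 - 1/2)$. Therefore $T_0$ is finite, and
$$ T_0 \ \leq \ C' \, (p_0 - 1/2)^{- \nu} \qquad \text{where} \quad \nu := \log_2 (2K). $$
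Given $p > 1/2$, take $p_0 := \min (p, 3/4)$, so that $p_0 - 1/2 \geq (p - 1/2) / 2$. By monotonicity, $\theta_{T_0} (p) \geq 1 - \ep_0$. Since $\xi_u (x) = +1$ implies $\eta_u (x) = 1$, Theorem \ref{th:line}.a follows from Lemma \ref{lem:condition}. \qed

\section{Proof of Theorem \ref{th:ring}} \label{sec:ring}

If $2t + 1 \leq n$, the state of a site at time $t$ has the same law on $\Z / n \Z$ as on $\Z$. By Theorem \ref{th:line}.a, the ring contains a zero at time $t$ with probability at most
$$ 2n \exp \big(- c \, [(p - 1/2)^{\nu} \, t]^a \big). $$
For part a, this tends to zero with $t = \lfloor (\log n)^{2/a} \rfloor$. For part b, it tends to zero with $t = \lfloor n/3 \rfloor$ and $b = 1 / (2 \nu)$. Since the configuration with only ones is absorbing, the theorem follows. \qed

\end{document}
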